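# Four noise modes prevent blow-up in the three-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lie-transport noise, which transports and stretches vorticity, can prevent blow-up in the 3D Navier–Stokes equations with probability arbitrarily close to one. This was previously known only with hyperviscosity. Our noise consists of four shear modes. For pure transport noise we prove more: the four modes can be fixed once and for all, and an amplitude polynomial in the size of the data suffices. Both proofs rest on the two-point motion of the four-mode flow for which Gess and Yaroslavtsev proved stabilization by noise.

## 1. Introduction

Write points of $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ as $x=(y,z)$ with $y\in\mathbb T^2$, and frequencies as $\xi=(k,m)$. Let $H^a$ be the Sobolev space of mean-zero, divergence-free fields, with $\|g\|_{H^a}^2=\sum|\xi|^{2a}|\hat g(\xi)|^2$. Let $P$ be the orthogonal projection of $L^2$ onto $H^0$. We study
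$$du+P\operatorname{div}(u\otimes u)\,dt+A\sum_jB_ju\circ dW^j=(\Delta u+f)\,dt,\qquad u(0)=u_0. \tag{1}$$
The $W^j$ are independent real Brownian motions. Given divergence-free fields $\sigma_j$, and with $\omega=\operatorname{curl}u$, there are two standard physical choices of $B_j$:
$$\text{(L)}\quad B_ju=P\big(\sigma_j\cdot\nabla u+(\nabla\sigma_j)^Tu\big)=P(\omega\times\sigma_j),\qquad\qquad \text{(T)}\quad B_ju=P(\sigma_j\cdot\nabla u).$$

Choice (T) is transport noise, which conserves energy. Choice (L) is Holm's Lie-transport noise [12], for which $\operatorname{curl}B_ju=\sigma_j\cdot\nabla\omega-\omega\cdot\nabla\sigma_j$. It conserves circulation, but neither energy nor enstrophy.

### Previous results

The question is whether such noise makes solutions with large data globally regular with high probability.

- Flandoli and Luo [8] proved this for the vorticity equation with the stochastic stretching term deleted. They explained why their method fails for (L) and left that case open.
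- For (T), Agresti proved it with hyperviscosity [1], and then for (1) itself [2]. The noise in [2] occupies a full shell $N\le|\xi|\le2N$. Its frequency and number of modes depend on the size of the data and on the desired probability.
- For (L), the best result is due to Agresti, Butori and Luongo [3]. It requires replacing $\Delta$ by a multiplier growing faster than $|\xi|^2$, such as $\Delta\log(1+\sqrt{-\Delta})$. The extra dissipation absorbs the stretching, and the case of the ordinary Laplacian is left open.

These works use isotropic noise in the scaling limit of Galeati [10].

### New results

For an integer $N\ge1$ we use the four fields
$$\sigma_1=\cos(Ny_1)e_2,\quad\sigma_2=\sin(Ny_1)e_2,\quad\sigma_3=\cos(Ny_2)e_1,\quad\sigma_4=\sin(Ny_2)e_1. \tag{2}$$
Fix $s\in(\frac12,1]$ and $R\ge1$. The data $u_0$ and $f\in L^2_{\rm loc}([0,\infty);H^0)$ are deterministic and satisfy
$$\|u_0\|_{H^s}+\|f\|_{L^1(0,\infty;H^s)}\le R. \tag{3}$$
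Equation (1) then has a unique maximal solution $u\in C([0,\tau);H^s)\cap L^2_{\rm loc}([0,\tau);H^{s+1})$. If $f$ is smooth, $u$ is smooth in space on $(0,\tau)$; see Section 2. Constants $C,c>0$, including those implicit in $\lesssim$, depend only on $s$.

**Theorem 1 (Lie-transport noise).** *In case (L), if $A\ge CR^2$, then for every $N\geq 1$,*
$$\mathbb P(\tau<\infty)\le \exp(CA^{42})\,N^{-c}.$$
*Thus, for each $R$ and $\varepsilon>0$, there is one noise of the form (2) for which each datum satisfying (3) has a global solution with probability at least $1-\varepsilon$.*

**Theorem 2 (a fixed transport noise).** *In case (T) with $N=1$, for every $A\ge2$,*
$$\mathbb P(\tau<\infty)\le CR^2A^{-(2s-1)/16}.$$

**Corollary 3.** *In either case there is an adapted, piecewise constant choice of $A$ (and of $N$ in case (L)), with almost surely finitely many jumps, for which the solution is almost surely global.*

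Theorem 1 removes the hyperviscosity from the global regularity theorem of [3], by a different choice of noise. Theorem 2 replaces the data-dependent noise of [2] by four fixed modes of frequency one.

Both theorems allow any smooth force compactly supported in time. This matters in view of the deterministic blow-up with smooth forcing announced by OpenAI in September 2026 (see [6] for the torus), which we do not use.

Our noise is anisotropic. We make no claim about (L) with isotropic noise, or with $N$ fixed.

### Method

Gess and Yaroslavtsev [11] showed that a fixed transport noise of amplitude $A$ dissipates a passive scalar at rate $cA^2$. Their key idea is to control the *two-point motion* uniformly in the diffusivity, by a Lyapunov function and exponential ergodicity. They showed that the modes (2) with $N=1$, which go back to [5], suffice.

We carry this idea over to the vector equation, working in Fourier space because of the pressure.

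- For (L), we build a Lyapunov functional for the two-point dynamics, uniformly in $N$. It replaces the missing energy inequality and is a mean-square form of Zeldovich's anti-dynamo theorem for planar flows [16].
- For (T), we prove a spectral gap for the matrix-valued two-point dynamics. This gives the dissipation time $A^{-2}\log A$ of [11], which is too short for the velocity to concentrate.

## 2. Preliminaries

### Norms

Tori carry normalized measure, and $\|\cdot\|$ is the $L^2$ norm. Let $\bar g(z)$ be the average of $g$ over $y$, and put $\tilde g=g-\bar g$. Let $g_m(y)$ be the $m$th Fourier coefficient in $z$, and let $\Pi_K$ project onto $|\xi|\le K$.

Put $r=\frac s2+\frac14\in(\frac12,s)$ and $\langle m\rangle=\max(1,|m|)$. We use anisotropic norms in the spirit of [7]:
$$|g|_p^2=\sum_m\langle m\rangle^{2r}\|g_m\|_{L^p(\mathbb T^2)}^2\quad(p=2,4),\qquad \|g\|_{Y(I)}^4=\int_I|g|_4^4\,dt,\qquad Y=Y(0,\infty).$$
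Since $r>\frac12$, the weighted $\ell^2$ space is a convolution algebra. Hence
$$|gh|_2\lesssim|g|_4|h|_4,\qquad |g\bar h|_2\lesssim|g|_2|\bar h|_2. \tag{4}$$
For mean-zero $g$, the two-dimensional Ladyzhenskaya inequality gives
$$|g|_4^2\lesssim|g|_2|\nabla g|_2,\qquad|\tilde g|_4^2\lesssim|g|_2|\nabla_yg|_2,\qquad\|g\|_{Y(I)}^2\lesssim\sup_I|g|_2^2+\int_I|\nabla g|_2^2. \tag{5}$$
Also $\sup_z\|g(\cdot,z)\|_{L^4}\lesssim|g|_4$. Hölder's and Ladyzhenskaya's inequalities therefore give
$$\Big|\int(g\cdot\nabla g)\cdot\Delta g\Big|\lesssim|g|_4\|\nabla g\|^{1/2}\|\Delta g\|^{3/2}. \tag{6}$$
For $g,h\in H^0$ we have $\bar g_3=\bar h_3=0$, so $\operatorname{div}(\bar g\otimes\bar h)=0$.

### A stochastic Gronwall inequality

Suppose that $dX+D\,dt\le(aX+h)\,dt+dM$ up to a stopping time $T$. Here $X,D,a,h\ge0$, the process $X$ is continuous, and $M$ is a continuous local martingale. If $\int_0^Ta\le a_0$ and $X_0+\int_0^Th\le h_0$ for constants $a_0,h_0$, then
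$$\mathbb P\Big(\sup_{t<T}\Big(X_t+\int_0^tD\Big)\ge\lambda\Big)\le e^{a_0}h_0/\lambda. \tag{7}$$
Indeed, multiplying by $\exp(-\int_0^ta)$ shows that $e^{-a_0}(X_t+\int_0^tD)$ is bounded by a nonnegative local martingale starting at $h_0$. Now apply the maximal inequality.

### Local theory

In both cases (L) and (T),
$$\operatorname{Re}\langle B_j^2g,g\rangle_{H^a}+\|B_jg\|_{H^a}^2\le C_{a,N}\|g\|_{H^a}^2. \tag{8}$$
To see this, put $B=|\nabla|^aB_j|\nabla|^{-a}$ and $h=|\nabla|^ag$. Up to a pseudodifferential operator of order zero, $B$ equals $P(\sigma_j\cdot\nabla)P$. So $Q=B+B^*$ has order zero. The left side of (8) equals
$$\operatorname{Re}\langle Bh,Qh\rangle=\tfrac12\langle[Q,\sigma_j\cdot\nabla]h,h\rangle+O(\|h\|^2),$$
and the commutator has order zero.

We use the following special case of [4, Theorem 3.3]. Consider an Itô equation in a Gelfand triple $V\subset H\subset V^*$. Assume that its linear part is bounded and coercive, its nonlinearity is a bounded bilinear map $[V^*,V]_{3/4}^2\to V^*$, and its force lies in $L^2_{\rm loc}V^*$. Then each $\mathcal F_0$-measurable initial value in $H$ has a unique maximal solution. Moreover, almost surely on $\{\tau<\infty\}$,
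$$\sup_{t<\tau}\|u\|_H^2+\int_0^\tau\|u\|_V^2=\infty.$$
This applies to (1) with $H=H^a$ and $V=H^{a+1}$ whenever $a>\frac12$ and $f\in L^2_{\rm loc}H^{a-1}$. Coercivity follows from (8), and $\|gh\|_{H^a}\le C_a\|g\|_{H^{a+1/2}}\|h\|_{H^{a+1/2}}$.

**Lemma 4.** *Almost surely, $\|u\|_{Y(0,\tau)}<\infty$ implies $\tau=\infty$.*

*Proof.* Suppose first that $u_0\in H^1$, and let $\tau_1\le\tau$ be the lifespan in $H^1$. By Itô's formula, (6) and (8),
$$d\|\nabla u\|^2+\|\Delta u\|^2dt\le\big[(C_{A,N}+C|u|_4^4)\|\nabla u\|^2+C\|f\|^2\big]dt+dM.$$
Apply (7), stopping when $t+\int_0^t|u|_4^4$ reaches $n$, and let $n\to\infty$. The blow-up criterion gives $\|u\|_{Y(0,\tau_1)}=\infty$ on $\{\tau_1<\infty\}$. By (5), the $Y$ norm is finite on compact subintervals of $[0,\tau)$. Hence $\tau_1=\tau$, and the claim follows.

In general, for almost every $t_0$, we have $u(t_0)\in H^1$ almost surely on $\{\tau>t_0\}$. Restart at such times and let $t_0\downarrow0$. ∎

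For smooth $f$, the same argument in $H^n$, using $\|u\otimes u\|_{H^n}\le C_n\|u\|_{H^2}\|u\|_{H^n}$, gives spatial smoothness on $(0,\tau)$.

We also need the linear equation
$$dw+A\sum_jB_jw\circ dW^j=(\Delta w+F)\,dt. \tag{9}$$
By (8) and the variational theory [13, Section 4.2], it is globally well posed and Itô's formula holds for its quadratic functionals. It decouples in $m$. We allow complex solutions.

Let $S(t,t')g$ be the solution with $F=0$ and value $g$ at time $t'$, and put $S(t)=S(t,0)$. For deterministic $g$ and $F$, the solution of (9) is
$$\mathcal S[g,F](t)=S(t)g+\int_0^tS(t,t')F(t')\,dt'.$$
By time homogeneity and Minkowski's inequality, our norm bounds for $S(\cdot)g$ extend to $\mathcal S[g,F]$, with $F$ measured in $L^1$ in time.

### The two-point generator

The separation $\rho$ of two particles moved by the fields (2) has generator
$$(1-\cos N\rho_1)\partial_2^2+(1-\cos N\rho_2)\partial_1^2.$$
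In Fourier variables this is
$$\mathcal Lp(k)=\sum_lc_{kl}\,(p(l)-p(k)),\qquad c_{kl}=\begin{cases}k_2^2/2,&l=k\pm Ne_1,\\k_1^2/2,&l=k\pm Ne_2,\\0,&\text{otherwise.}\end{cases}$$
Note that $c_{kl}=c_{lk}\le|l|^2/2$ and $\sum_lc_{kl}=|k|^2$.

Expand the sines and cosines in (2) into exponentials. The cross terms cancel, so for a scalar $\phi$ and a bounded weight $p(k,m)$,
$$\sum_j\sum_\xi p\,|\widehat{\sigma_j\cdot\nabla\phi}|^2=\sum_\xi(\mathcal Lp+|k|^2p)\,|\hat\phi|^2. \tag{10}$$

## 3. Lie-transport noise

In this section $B_j$ is given by (L) and $A\ge1$.

For $\sigma=\varphi(y_1)e_2$, the square of the operator $\omega\mapsto\sigma\cdot\nabla\omega-\omega\cdot\nabla\sigma$ is
$$\omega\mapsto\varphi^2\partial_2^2\omega-2\varphi\varphi'\partial_2\omega_1\,e_2.$$
Summing over (2), and using that curl is injective on $H^0$, gives $\sum_jB_j^2=\Delta_y$. So the Itô form of (9) is
$$dw=(\mathcal Aw+F)\,dt-A\sum_jB_jw\,dW^j,\qquad\mathcal A=\Delta+\tfrac12A^2\Delta_y.$$
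When $F=0$, a Hermitian form $q(w)=q(w,w)$ has Itô drift
$$\mathcal Gq(w)=2\operatorname{Re}q(w,\mathcal Aw)+A^2\sum_jq(B_jw).$$

### 3.1 The Lyapunov functional

**Proposition 5.** *For all $A,N\geq1$ there is a Hermitian form $\mathcal E$, given by a matrix Fourier multiplier, such that*
$$|w|_2^2\le\mathcal E(w)\le CA^{10}|w|_2^2,\qquad\mathcal G\mathcal E(w)\le-|\nabla w|_2^2.$$

*Proof.* The equation decouples in $m$. It therefore suffices to prove this with unweighted $L^2$ norms and then insert the weights $\langle m\rangle^{2r}$.

**Step 1: triangular variables.** For a vector field $w=(w_h,w_3)$ define
$$\zeta[w]=\partial_1w_2-\partial_2w_1,\qquad\widehat{\theta[w]}=\mathbf 1_{k\ne0}\Big(\hat w_3-\frac{m\,k\cdot\hat w_h}{|k|^2}\Big).$$
Both vanish on gradients and constants, so they are unchanged by $P$.

For $w\in H^0$, the horizontal Helmholtz decomposition gives $w=b+\theta e_3+\nabla\pi$. Here $b$ is horizontal, $\operatorname{div}_yb=0$, $\bar b=\bar w$ and $\zeta[b]=\zeta$. Incompressibility gives $\hat\theta=|\xi|^2|k|^{-2}\hat w_3$. Consequently,
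$$\|b\|^2=\|\bar w\|^2+\sum_{k\ne0}\frac{|\hat\zeta|^2}{|k|^2},\qquad\|w\|^2=\|b\|^2+\sum_{k\ne0}\frac{|k|^2}{|\xi|^2}|\hat\theta|^2,\qquad\|\nabla w\|^2=\|\nabla b\|^2+\|\nabla_y\theta\|^2, \tag{11}$$
where the sums also run over $m$. Moreover $\|\nabla_yb\|=\|\zeta\|$.

Let $\sigma^\perp=e_3\times\sigma$. Since $\operatorname{curl}w=\operatorname{curl}(b+\theta e_3)$,
$$\operatorname{curl}w\times\sigma_j=\zeta\sigma_j^\perp+(\sigma_j\cdot\nabla w_3-\sigma_j\cdot\partial_zw)e_3=\zeta\sigma_j^\perp+(\sigma_j\cdot\nabla\theta-\sigma_j\cdot\partial_zb)e_3. \tag{12}$$
Therefore
$$\zeta[B_jw]=\sigma_j\cdot\nabla\zeta,\qquad\theta[B_jw]=\sigma_j\cdot\nabla\theta+h_j, \tag{13}$$
where
$$\hat h_j=-\mathbf 1_{k\ne0}\Big(\widehat{\sigma_j\cdot\partial_zb}+\frac{m\,k}{|k|^2}\cdot\widehat{\zeta\sigma_j^\perp}\Big).$$
Thus $\zeta$ is a passive scalar, and $\theta$ is a passive scalar forced by $b$.

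**Step 2: the field $b$.** Put $q_0=\|b\|^2$, and let $\zeta_>$ be the part of $\zeta$ with $|k|>N/2$. By (10)–(13),
$$\mathcal Gq_0\le-2\|\nabla b\|^2+A^2\sum_{k\ne0}\Big(\sum_{l\ne0}\frac{c_{kl}}{|l|^2}-1\Big)|\hat\zeta|^2+A^2\sum_j\big\|\overline{\zeta\sigma_j^\perp}\big\|^2.$$
The bracket is at most $1$, because $k$ has four neighbours and $c_{kl}\le|l|^2/2$. If $|k|\le N/2$, every neighbour has $|l|\ge|k|$, so the bracket is at most $0$. The last sum involves only $k\in\{\pm Ne_1,\pm Ne_2\}$ and is at most $\|\zeta_>\|^2$. Hence
$$\mathcal Gq_0\le-2\|\nabla b\|^2+2A^2\|\zeta_>\|^2.$$

To absorb the last term, put
$$q_1=\sum p_1|\hat\zeta|^2,\qquad p_1(k)=(|k|^2+16A^2N^2)^{-1}.$$
Then $q_1\le q_0$. On $\mathbb R^2$ we have $\partial_i^2p_1\le6p_1^2$, and $p_1(k')\le2p_1(k)$ when $|k'-k|\le N$. Taylor's formula gives $\mathcal Lp_1\le12N^2|k|^2p_1^2$, so $A^2\mathcal Lp_1\le|k|^2p_1$. By (10),
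$$\mathcal Gq_1=\sum(A^2\mathcal Lp_1-2|\xi|^2p_1)|\hat\zeta|^2\le-\sum|k|^2p_1|\hat\zeta|^2\le-\frac{\|\zeta_>\|^2}{65A^2}.$$
It follows that
$$\mathcal G(q_0+130A^4q_1)\le-2\|\nabla b\|^2. \tag{14}$$

**Step 3: the scalar $\theta$.** Put
$$q_2=\sum p_2|\hat\theta|^2,\qquad p_2=\min\big(1,\,2A^2|k|^2/|\xi|^2\big).$$
Where $p_2=1$, we have $\mathcal Lp_2\le0$. Where $p_2<1$, we have $\mathcal Lp_2\le|k|^2$ and $2|\xi|^2p_2=4A^2|k|^2$. In both cases
$$A^2\mathcal Lp_2-2|\xi|^2p_2\le-2|k|^2.$$
Since $p_2m^2/|k|^2\le2A^2$, we also have $\sum p_2|\hat h_j|^2\lesssim A^2\|\nabla b\|^2$. By (10) and (13),
$$\mathcal Gq_2\le-2\|\nabla_y\theta\|^2+CA^3\|\nabla_y\theta\|\|\nabla b\|+CA^4\|\nabla b\|^2\le-\|\nabla_y\theta\|^2+C_1A^6\|\nabla b\|^2$$
for some $C_1\ge1$. By (11) and (14), the form
$$\mathcal E=q_2+C_1A^6(q_0+130A^4q_1)$$
has the required properties. ∎

By Proposition 5, $\mathcal E(S(t)g)+\int_0^t|\nabla Sg|_2^2$ is a nonnegative supermartingale. Integrating the tail bound (7) and using (5), we obtain, uniformly in $N$,
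$$\mathbb E\int_0^\infty|\nabla Sg|_2^2\lesssim A^{10}|g|_2^2,\qquad\mathbb E\sup_t|Sg|_2+\mathbb E\|Sg\|_Y\lesssim A^5|g|_2. \tag{15}$$

### 3.2 Homogenization in the norm $Y$

**Lemma 6.** *For $g\in H^1$,*
$$\mathbb E\|S(t)g-e^{t\mathcal A}g\|_Y\lesssim A^6N^{-1/26}\|g\|_{H^1}.$$

*Proof.* The deterministic energy identity and (5) give $\|e^{t\mathcal A}g\|_Y\lesssim|g|_2$. In view of (15), we may assume $N\ge3$. Put $K=N^{2/13}\le N/2$.

First let $g$ be a single Fourier mode of norm one, with frequency $\xi_0=(k_0,m_0)$ and $|\xi_0|\le K$. The solution $v=Sg$ has only the frequencies $(k_0+Nn,m_0)$, $n\in\mathbb Z^2$. Hence
$$v-e^{t\mathcal A}g=e^{i\xi_0\cdot x}\,\psi(t,Ny)$$
for a function $\psi(t,\cdot)$ on $\mathbb T^2$. Since $|k_0+Nn|\ge N|n|/2$, estimate (15) gives
$$\mathbb E\int_0^\infty\|\nabla\psi\|^2\le4N^{-2}\,\mathbb E\int_0^\infty\|\nabla v\|^2\lesssim A^{10}N^{-2}.$$

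We next estimate the mean $\hat\psi(0)$. It starts at zero and solves
$$d\hat\psi(0)=-\big(|\xi_0|^2+\tfrac12A^2|k_0|^2\big)\hat\psi(0)\,dt-A\sum_j\widehat{B_jv}(\xi_0)\,dW^j.$$
Write the vertical component in (12) as $\operatorname{div}_y(\sigma_jv_3)-\partial_z(\sigma_j\cdot v)$. Only modes of $v$ with $|n|=1$ contribute at frequency $\xi_0$. With $\zeta=\zeta[v]$, this gives
$$|\widehat{B_jv}(\xi_0)|\lesssim N^{-1}\|\nabla\zeta\|+K\|\nabla\psi\|.$$
By (13), $\zeta$ is a passive scalar, so $2\int_0^\infty\|\nabla\zeta\|^2\le\|\zeta(0)\|^2\le K^2$ pathwise. Itô's formula for $|\hat\psi(0)|^2$ now shows that
$$Z:=\int_0^\infty\big(\|\psi\|^2+\|\nabla\psi\|^2\big)\,dt\qquad\text{satisfies}\qquad\mathbb EZ\lesssim A^{12}K^2N^{-2}.$$

The map $y\mapsto Ny$ preserves measure. We may therefore apply Ladyzhenskaya's inequality to $\psi$ itself, without losing a power of $N$. Together with (15), this gives
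$$\mathbb E\|v-e^{t\mathcal A}g\|_Y\lesssim K\,\mathbb E\big[\sup_t\|\psi\|^{1/2}Z^{1/4}\big]\le K\big(\mathbb E\sup_t\|\psi\|\big)^{1/2}(\mathbb EZ)^{1/4}\lesssim A^6K^{3/2}N^{-1/2}.$$

For general $g$, sum this estimate over $|\xi_0|\le K$, using $\sum_{|\xi|\le K}|\hat g(\xi)|\lesssim K^{3/2}\|g\|$. For the remaining modes use (15) and $|g-\Pi_Kg|_2\le K^{-1/4}\|g\|_{H^1}$, which holds because $r\le\frac34$. Finally, $K^3N^{-1/2}=K^{-1/4}=N^{-1/26}$. ∎

### 3.3 Proof of Theorem 1

**Step 1: a deterministic solution.** Put $L=N^{1/104}$, and let $V$ be the local strong solution of
$$\partial_tV=\mathcal AV-P\operatorname{div}(V\otimes V)+\Pi_Lf,\qquad V(0)=\Pi_Lu_0.$$
Large viscosity in only some directions is known to give regularity; compare [15]. We need the following bounds.

Since $\operatorname{div}(\bar V\otimes\bar V)=0$, we may replace $V\otimes V$ by $\tilde V\otimes V+\bar V\otimes\tilde V$. By (4) and (5),
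$$\frac d{dt}|V|_2^2+2|\nabla V|_2^2+A^2|\nabla_yV|_2^2\le C|V|_2|\nabla_yV|_2^{1/2}|\nabla V|_2^{3/2}+2|f|_2|V|_2.$$
The first term on the right is at most $|\nabla V|_2^2+C|V|_2^4|\nabla_yV|_2^2$. If $A\ge CR^2$ with $C$ large, it is absorbed as long as $|V|_2\le2R$. By continuity, throughout the lifespan of $V$,
$$|V|_2\le R,\qquad\int|\nabla V|_2^2\lesssim R^2,\qquad\|V\|_Y\lesssim R.$$

By (6),
$$\frac d{dt}\|\nabla V\|^2+\|\Delta V\|^2\le C|V|_4^4\|\nabla V\|^2+2\|\Pi_Lf\|_{H^1}\|\nabla V\|.$$
Hence $V$ is global, and
$$\int_0^\infty\|P\operatorname{div}(V\otimes V)\|_{H^1}\lesssim\int_0^\infty\|V\|_{H^2}^2\lesssim L^2e^{CR^4}.$$

**Step 2: the linear error.** Define
$$v=\mathcal S\big[u_0,\ f-P\operatorname{div}(V\otimes V)\big]-V.$$
Write $V$ by Duhamel's formula for $e^{t\mathcal A}$. Apply Lemma 6 to $\Pi_Lu_0$ and $\Pi_Lf-P\operatorname{div}(V\otimes V)$. Apply (15) to $(1-\Pi_L)u_0$ and $(1-\Pi_L)f$. With $c=(s-r)/208$, we get
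$$\mathbb E\|v\|_Y\lesssim A^6e^{CR^4}\big(L^2N^{-1/26}+L^{r-s}\big)\lesssim A^6e^{CR^4}N^{-2c}. \tag{16}$$

**Step 3: the nonlinear error.** On $[0,\tau)$, the field $w=u-V-v$ starts at zero and solves (9) with $F=P\operatorname{div}G$, where $G=V\otimes V-u\otimes u$. Put $\alpha=|V|_4+|v|_4+|w|_4$. By (4) and (5),
$$|G|_2\lesssim\alpha\big(|v|_4+|w|_2^{1/2}|\nabla w|_2^{1/2}\big).$$
Because $\mathcal E$ is a Fourier multiplier form, $|\mathcal E(w,P\operatorname{div}G)|\lesssim A^{10}|\nabla w|_2|G|_2$. Proposition 5 and Young's inequality give
$$d\mathcal E(w)+\tfrac12|\nabla w|_2^2\,dt\le\big(CA^{40}\alpha^4\mathcal E(w)+CA^{20}\alpha^2|v|_4^2\big)\,dt+dM.$$

Let $T$ be the minimum of $\tau$ and the first time at which $\|v\|_{Y(0,t)}=N^{-c}$ or $\|w\|_{Y(0,t)}=1$. Then
$$\int_0^T\alpha^4\lesssim R^4,\qquad\int_0^T\alpha^2|v|_4^2\lesssim R^2N^{-2c}.$$
By (7) and (5),
$$\mathbb P\big(\|w\|_{Y(0,T)}\ge1\big)\lesssim e^{CA^{40}R^4}A^{20}R^2N^{-2c}.$$
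By (16), $\mathbb P(\|v\|_Y\ge N^{-c})\lesssim A^6e^{CR^4}N^{-c}$.

Outside these two events, $T=\tau$ and $\|u\|_{Y(0,\tau)}\lesssim R$. Lemma 4 then gives $\tau=\infty$. Since $R^4\le A^2$, the theorem follows. ∎

## 4. A fixed transport noise

Now $B_j$ is given by (T), $N=1$ and $A\ge2$. Each $B_j$ is skew-symmetric, with $B_j\bar w=0$ and $\overline{B_jw}=0$. Thus $\bar w$ and $\tilde w$ decouple in (9). For $F=P\operatorname{div}G$ we have, pathwise,
$$|w(t)|_2^2+\int_{t'}^t|\nabla w|_2^2\le|w(t')|_2^2+\int_{t'}^t|G|_2^2, \tag{17}$$
and the same holds for $\tilde w$.

### 4.1 A spectral gap for the two-point dynamics

Estimating the mean energy spectrum in $\ell^2$ is an idea used for scalars by Luo, Tang and Zhao [14]. The next lemma compares $\mathcal L$ with the Margulis–Gabber–Galil expander [9].

**Lemma 7.** *For $a\in\ell^2(\mathbb Z^2\setminus\{0\})$, summing over unordered pairs,*
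$$\sum_{\{k,l\}}c_{kl}|a_k-a_l|^2\ge\frac1{450}\sum_k|a_k|^2.$$

*Proof.* Normalize $\|a\|_{\ell^2}=1$. By symmetry, assume that $\Gamma=\{k\ne0:|k_1|\le|k_2|\}$ carries at least half of $\sum|a_k|^2$.

Let $J(k)=(k_1+k_2,k_2)$. The sets $\Gamma$, $J^3\Gamma$ and $J^{-3}\Gamma$ are disjoint, so one of the last two carries at most a quarter. Hence
$$3\|a\circ J-a\|_{\ell^2}\ge\|a\circ J^{\pm3}-a\|_{\ell^2}\ge\tfrac1{\sqrt2}-\tfrac12>\tfrac15.$$
On each row, $J$ is a translation by $|k_2|$ unit steps. The triangle inequality gives
$$\|a\circ J-a\|_{\ell^2}^2\le\sum_kk_2^2|a_{k+e_1}-a_k|^2,$$
and the claim follows. ∎

**Proposition 8.** *Let $\gamma=1/1350$. If $\bar g=0$, then*
$$\mathbb E|S(t)g|_2^2\lesssim Ae^{-\gamma A^2t}|g|_2^2.$$

*Proof.* It suffices to treat a single $m$. Let $v=Sg$. For $k\ne0$, let $P_k$ be the projection onto the plane $E_k=(k,m)^\perp$, and put
$$C_k=\mathbb E\big[\hat v(k,m)\hat v(k,m)^*\big].$$
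This is a nonnegative matrix with $C_k=P_kC_kP_k$. Expanding (2) into exponentials and applying Itô's formula gives
$$\dot C_k=-2|\xi|^2C_k+A^2\sum_lc_{kl}\Big(P_kC_lP_k-\tfrac12P_kP_lC_k-\tfrac12C_kP_lP_k\Big).$$
Take the Hilbert–Schmidt product with $C_k$ and sum over $k$. The sums converge by (17), and we obtain
$$\frac12\frac d{dt}\sum_k\|C_k\|_{HS}^2\le-A^2\sum_{\{k,l\}}c_{kl}\|C_kP_l-P_kC_l\|_{HS}^2. \tag{18}$$

If $c_{kl}>0$, the angle between $(k,m)$ and $(l,m)$ is at most $\pi/4$. Indeed, suppose $l=k+e_1$ and put $h^2=k_2^2+m^2\ge1$. The cross product has length $h$, while the scalar product is $k_1(k_1+1)+h^2\ge h$.

Therefore $Q=P_k|_{E_l}:E_l\to E_k$ has one singular value equal to $1$ and the other at least $1/\sqrt2$. So $\|Q^{-1}\|_{HS}^2\le3$, and
$$|\operatorname{tr}C_k-\operatorname{tr}C_l|^2=\big|\operatorname{tr}\big((C_kQ-QC_l)Q^{-1}\big)\big|^2\le3\|C_kP_l-P_kC_l\|_{HS}^2.$$
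Apply Lemma 7 to $a_k=\operatorname{tr}C_k\ge\|C_k\|_{HS}$. Then (18) yields
$$\Big(\sum_k\|C_k(t)\|_{HS}^2\Big)^{1/2}\le e^{-\gamma A^2t}\|g\|^2.$$

Finally, the energy identity and Cauchy–Schwarz give
$$\frac d{dt}\mathbb E\|v\|^2\le-2A^2\,\mathbb E\|v\|^2+2A^2\sum_{|k|\le A}\operatorname{tr}C_k\le-2A^2\,\mathbb E\|v\|^2+CA^3e^{-\gamma A^2t}\|g\|^2.$$
Integrating proves the claim. ∎

Choose $t_A=CA^{-2}\log A$ so that $\mathbb E|S(t_A)g|_2^2\le A^{-2}|g|_2^2$ whenever $\bar g=0$.

**Lemma 9.** *If $w$ solves (9) with deterministic initial value and $F=P\operatorname{div}G$, where $G$ is progressively measurable, then*
$$\mathbb E\int_0^\infty|\tilde w|_2^2\lesssim t_A\Big(|\tilde w(0)|_2^2+\mathbb E\int_0^\infty|G|_2^2\Big).$$

*Proof.* Put $I_n=[nt_A,(n+1)t_A]$, $a_n=\mathbb E|\tilde w(nt_A)|_2^2$ and $b_n=\mathbb E\int_{I_n}|G|_2^2$.

On $I_n$, split $\tilde w$ into $S(t,nt_A)\tilde w(nt_A)$ and a forced solution starting at zero. Independence of Brownian increments and (17) give $a_{n+1}\le\frac12a_n+2b_n$. Also, by (17), $\mathbb E\int_{I_n}|\tilde w|_2^2\le t_A(a_n+b_n)$. Sum over $n$. ∎

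### 4.2 The linear solution does not concentrate

Put $\beta=(2s-1)/16$.

**Proposition 10.** *If $\bar g=0$, then $\mathbb E\|Sg\|_Y^2\lesssim A^{-\beta}\|g\|_{H^s}^2$.*

*Proof.* Put $K=A^{1/8}$. By (17) and (5),
$$\|S(1-\Pi_K)g\|_Y^2\lesssim K^{2(r-s)}\|g\|_{H^s}^2=A^{-\beta}\|g\|_{H^s}^2.$$
We may thus assume $g=\Pi_Kg$. Let $v=Sg$. The same estimates give $\mathbb E\|v\|_{Y(t_A,\infty)}^2\lesssim A^{-2}|g|_2^2$. It remains to treat the interval $(0,t_A)$.

**Step 1: reduction to scalar transport.** Fix $|m|\le K$. We use the Craya–Herring orthonormal basis of $E_k$,
$$n^1(k)=\frac{(-k_2,k_1,0)}{|k|},\qquad n^2(k)=\frac{(-mk/|k|,\ |k|)}{|(k,m)|}.$$
These symbols satisfy $|\nabla_k^in^a|\le C_i|k|^{-i}$ uniformly in $m$. Define $\phi:\mathbb T^2\to\mathbb C^2$ by $\hat\phi^a(k)=n^a(k)\cdot\hat v(k,m)$. Then $\|\phi\|=\|v_m\|\le\|g_m\|$. By Mikhlin's theorem, $\|v_m\|_{L^4}\lesssim\|\phi\|_{L^4}$.

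In these variables write $B_j=D_j+R_j$, where $D_j=\sigma_j\cdot\nabla$ acts componentwise. We claim that
$$\|R_j\phi\|_{L^4}+\|[R_j,D_j]\phi\|_{L^4}\lesssim K\|\phi\|. \tag{19}$$

For $e=\pm e_1$ put $\kappa_e(k)=k_2$, and for $e=\pm e_2$ put $\kappa_e(k)=k_1$. The operator $D_j$ is a linear combination of two frequency shifts $k\mapsto k+e$ with coefficients $i\kappa_e(k)$. The operator $R_j$ is the same combination with coefficients
$$\rho_e(k)=i\kappa_e(k)\big(n^a(k+e)\cdot n^b(k)-\delta_{ab}\big)_{a,b}.$$
The diagonal entries of the matrix in brackets are $-\frac12|n^a(k+e)-n^a(k)|^2$. With $l=k+e$, the off-diagonal entries are
$$n^1(l)\cdot n^2(k)=-\frac{m\,(l_1k_2-l_2k_1)}{|l|\,|k|\,|(k,m)|}$$
and the same expression with $k$ and $l$ exchanged. The numerator is linear in $k$. Hence, for real $|k|\ge2$,
$$|\rho_e(k)|\lesssim K|k|^{-1},\qquad|\nabla\rho_e(k)|\lesssim K|k|^{-2}.$$
For $|k|\le4$, the coefficients are bounded directly.

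The commutator $[R_j,D_j]$ is a combination of shifts with coefficients
$$\rho_e(k+e')\kappa_{e'}(k)-\kappa_{e'}(k+e)\rho_e(k)=O(K|k|^{-1}).$$
So both operators in (19) gain one derivative, with norm $O(K)$. The embedding $H^1(\mathbb T^2)\subset L^4(\mathbb T^2)$ proves (19).

**Step 2: an $L^4$ estimate.** Let $\Phi(\phi)=\int|\phi|^4$. Incompressibility gives $\Phi'(\phi)D_j\phi=0$ for every smooth $\phi$. Differentiating this identity in a direction $\psi$ gives
$$\Phi''(\phi)(D_j\phi,\psi)+\Phi'(\phi)D_j\psi=0.$$
Taking $\psi=D_j\phi+2R_j\phi$, we obtain
$$\Phi''(\phi)(B_j\phi,B_j\phi)+\Phi'(\phi)B_j^2\phi=\Phi''(\phi)(R_j\phi,R_j\phi)+\Phi'(\phi)\big([R_j,D_j]+R_j^2\big)\phi.$$
By (19), the right side is at most $CK^2\|g_m\|\Phi^{3/4}$. The viscous contribution to $d\Phi$ is nonpositive.

The solution is smooth in space, so Itô's formula applies. By Young's inequality, the drift of $\Phi$ is at most
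$$CA^2K^2\|g_m\|\Phi^{3/4}\le t_A^{-1}\Phi+Ct_A^3\big(A^2K^2\|g_m\|\big)^4.$$
Bernstein's inequality gives $\Phi(\phi(0))\lesssim K^2\|g_m\|^4$. Localization and Gronwall's lemma then yield
$$\mathbb E\,\Phi(\phi(t))\lesssim(K^2\log A)^4\|g_m\|^4\qquad(t\le t_A).$$
By Minkowski's and Jensen's inequalities,
$$\mathbb E\|v\|_{Y(0,t_A)}^2\le\sum_m\langle m\rangle^{2r}\Big(\int_0^{t_A}\mathbb E\|v_m\|_{L^4}^4\Big)^{1/2}\lesssim A^{-1/2}(\log A)^{5/2}|g|_2^2.$$
Since $\beta\le1/16$, this proves the proposition. ∎

### 4.3 Proof of Theorem 2

We may assume that $R^2A^{-\beta}$ is smaller than a constant of our choice, since otherwise the claim is trivial. Then $R^2t_A$ is small, and $R^4t_A\lesssim R^2A^{-\beta}$.

Let $U=\mathcal S[\bar u_0,\bar f]$ and $v=\mathcal S[\tilde u_0,\tilde f]$. The field $U$ solves a deterministic heat equation in $z$, so $\sup_t|U|_2\le R$ and $\|U\|_Y\lesssim R$. Proposition 10 and Lemma 9 give
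$$\mathbb E\|v\|_Y^2\lesssim R^2A^{-\beta},\qquad\mathbb E\int_0^\infty|v|_2^2\lesssim R^2t_A.$$

Put $q=u-U$. Let $T$ be the minimum of $\tau$ and the first time at which $\|q\|_{Y(0,t)}=\delta$, where $\delta\in(0,1)$ is chosen below. Define
$$G=-\mathbf 1_{t<T}\,\big(q\otimes q+U\otimes\tilde q+\tilde q\otimes U\big),\qquad\Theta=\mathbb E\int_0^\infty|G|_2^2.$$
By (4), $\Theta<\infty$.

Let $w$ solve (9) with $w(0)=0$ and $F=P\operatorname{div}G$. Tensor products of horizontal means have zero divergence, so $q=v+w$ on $[0,T)$. By (17), (5) and Lemma 9,
$$\mathbb E\|w\|_Y^2\lesssim\Theta,\qquad\mathbb E\int_0^\infty|\tilde w|_2^2\lesssim t_A\Theta.$$
Using both inequalities in (4),
$$\Theta\lesssim\delta^2\,\mathbb E\|q\|_{Y(0,T)}^2+R^2\,\mathbb E\int_0^T|\tilde q|_2^2\lesssim\delta^2\big(R^2A^{-\beta}+\Theta\big)+R^2t_A\big(R^2+\Theta\big).$$

Fix $\delta$ small, depending only on $s$. The terms containing $\Theta$ on the right can then be absorbed, so $\Theta\lesssim R^2A^{-\beta}$. Consequently,
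$$\mathbb P\big(\|q\|_{Y(0,T)}\ge\delta\big)\lesssim R^2A^{-\beta}.$$
Outside this event, $T=\tau$ and $\|u\|_{Y(0,\tau)}\lesssim R$. Lemma 4 gives $\tau=\infty$. ∎

## 5. Proof of Corollary 3

Both proofs give a constant $C_*$ with the following property. For each integer $R$, there are noise parameters such that $\|u\|_{Y(0,\tau)}<C_*R$ with probability at least $\frac12$, for each datum satisfying (3).

Run the equation with these parameters until the first time $T$ at which $\|u\|_{Y(0,T)}=C_*R$. By Lemma 4, either $T=\infty$ and the solution is global, or $T<\tau$.

In the second case, restart at time $T$, replacing $R$ by the least positive integer that bounds $\|u(T)\|_{H^s}+\|f\|_{L^1H^s}$. The Brownian increments after $T$ are independent of the past. So each stage is the last with conditional probability at least $\frac12$. Almost surely there are only finitely many stages, and the last one has infinite length. ∎
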